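\documentclass[12pt,a4paper]{article}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{thmx}{Theorem}\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{conj}{Conjecture}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\CP}{\mathbb{CP}}\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Rp}{\mathcal R^+}\newcommand{\Conc}{\widetilde{\mathcal R}^+}
\newcommand{\ind}{\operatorname{inddif}}\newcommand{\susp}{\operatorname{susp}}
\newcommand{\scal}{\operatorname{scal}}\newcommand{\ch}{\operatorname{ch}}
\newcommand{\tor}{g_{\mathrm{tor}}}\newcommand{\MT}{\mathrm{MTSpin}(4)}
\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}

\title{Families, Concordances and the Range of the Index Difference}
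\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a closed connected spin manifold of dimension $d$ that admits positive scalar curvature (psc). We show that every real $K$-theory class of degree $-d-1$ on every finite complex is the index difference of a family of psc metrics on $M$ if and only if $d\geq5$. In these dimensions the index difference is therefore integrally surjective on all homotopy groups. On a four-manifold with $b_2=0$, such as $S^4$, it vanishes on all finite complexes. The strong concordance-implies-isotopy conjecture fails for every oriented psc four-manifold that has a finite spin cover.
\end{abstract}

\section{Introduction}

Our aim is to decide in which dimensions families of psc metrics carry as much index theory as concordances do.

\subsubsection*{Background}

Let $M^d$ be a closed connected spin manifold with a psc metric $g_0$, and let $\Rp(M)$ be its space of psc metrics. The Dirac operator of a psc metric is invertible. Joining a family of such metrics linearly to $g_0$ therefore defines Hitchin's \emph{index difference} \cite{Hit74}
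\[
 \ind\colon[X,\Rp(M)]\longrightarrow KO^{-d-1}(X).
\]
Its image on homotopy groups was studied in \cite{Hit74,HSS14,CSS18}. For $d\geq6$, Botvinnik, Ebert and Randal-Williams \cite{BERW17} proved that $\pi_k\Rp(M)\to KO_{k+d+1}$ is rationally surjective, and surjective whenever the target is $\Z/2$. Their integral results are partial and depend on numerators of Bernoulli numbers. Integral surjectivity is known after stabilising by products with a Bott manifold \cite[Theorem B]{ERW19}.

Hertl \cite{Her23} introduced the space $\Conc(M)$ of psc block metrics and a comparison map $\susp\colon\Rp(M)\to\Conc(M)$. He showed that the index difference factors through $\susp$, and he considered the following statement.

\begin{conj}[Strong concordance-implies-isotopy]
The map $\susp$ is a weak homotopy equivalence.
\end{conj}

His Theorem D uses the index to refute this in dimensions two and three, where $\Rp(M)$ is contractible \cite{RS01,BK19}. Frenck and Hertl \cite{FH26} have since related $\Conc(M)$ to Stolz's exact sequence and obtained new detection results for $d\geq6$. For particular four-manifolds, gauge theory detects non-trivial topology in $\Rp(M)$; see \cite{Rub01,AR25} and, for the sphere, \cite{KPT26}. By Ruberman's examples, $\susp$ need not be injective on components.

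\subsubsection*{Statement of the results}

\begin{thmx}\label{A}
Let $(M^d,g_0)$ be a closed connected spin psc manifold. The map
$\ind\colon[X,\Rp(M)]\to KO^{-d-1}(X)$ is surjective for all finite CW complexes $X$ if and only if $d\geq5$. In that case
\[
 \pi_k(\Rp(M),g_0)\longrightarrow KO_{k+d+1}
\]
is surjective for all $k\geq0$ and split surjective for all $k\geq1$.
\end{thmx}

This replaces rational by integral surjectivity, replaces spheres by arbitrary finite complexes, and lowers the dimension bound from six to five, which is optimal. In dimension four there are block families that no family of metrics reaches.

\begin{thmx}\label{B}
Let $M$ be a closed connected oriented psc four-manifold.
\begin{enumerate}
\item If $M$ is spin and $b_2(M)=0$, then the index difference vanishes on all finite complexes. Moreover, $\pi_k(\susp)$ is not surjective for $k\equiv3,4,5,7\bmod8$.
\item If $M$ has a finite spin cover, then $\susp$ is not a weak homotopy equivalence.
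\end{enumerate}
\end{thmx}

The homotopy-theoretic input to Theorem \ref{A} concerns $\MT$, the Thom spectrum of the negative of the universal bundle over $B\mathrm{Spin}(4)$. Let $\alpha\colon\MT\to\Sigma^{-4}KO$ be its Atiyah--Bott--Shapiro orientation.

\begin{thmx}\label{C}
For every finite connected pointed complex $X$, the map
\[
 \alpha\colon[\Sigma^\infty X,\MT]\longrightarrow\widetilde{KO}{}^{-4}(X)=\widetilde{KSp}(X)
\]
is surjective.
\end{thmx}

We do not decide the conjecture for $d\geq5$; see Section \ref{s:open}.

\subsubsection*{Outline of this paper}

Section \ref{s:found} collects the results on psc metrics that we quote. Section \ref{s:MT} proves Theorem \ref{C}. Section \ref{s:five} turns bundles of four-manifolds into families of psc metrics on $S^5$ and proves Theorem \ref{A} for $d\geq5$. Section \ref{s:four} uses the Seiberg--Witten equations to prove Theorem \ref{B} and the rest of Theorem \ref{A}.

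\section{Foundations}\label{s:found}

We fix notation and recall four facts. Boundaries are collared, and $\Rp(Y)_h$ is the space of psc metrics on $Y$ that equal $h+dt^2$ near $\partial Y$. The torpedo metric on a disc is denoted by $\tor$. We invert weak equivalences without comment.

\begin{itemize}
\item[(C)] Attaching a cylinder induces a weak equivalence of spaces of psc metrics, also in the presence of corners. A smooth path $h_t$ of psc metrics, run slowly enough, gives a concordance $h_t+dt^2$ that is invertible up to isotopy. See \cite[\S2]{BERW17} and \cite[\S2]{ERW19}.

\item[(S)] (Chernysh's theorem; see \cite[Theorem 3.2.3]{ERW19} and \cite{EF21}.) Let $N$ be compact and $c\geq3$. Let $N\times D^c\subset Y$ meet $\partial Y$ in $\partial N\times D^c$, compatibly with the collars. Let $n$ be a collared metric on $N$ such that $n+\tor$ is psc and compatible with $h$. Then the metrics equal to $n+\tor$ near $N\times D^c$ form a weakly equivalent subspace of $\Rp(Y)_h$.
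\end{itemize}

By (S), an interior surgery on a two-sphere in a five-manifold induces an equivalence of spaces of psc metrics. This equivalence commutes with gluing along the boundary.

Put $A=\Rp(D^5)_{\mathrm{round}}\simeq\Rp(S^5)$, based at $\tor$. For a connected oriented five-manifold $Y$, we can make metrics standard on a disc by (S) and then replace $\tor$ by an element of $A$. This defines a homotopy class
\[
 \#\colon A\times\Rp(Y)_h\longrightarrow\Rp(Y)_h .
\]
Any two oriented discs are isotopic. Hence $\#$ commutes with gluing, with orientation-preserving diffeomorphisms and with the surgery equivalences.

For a complete spin manifold $N$ with a uniformly psc metric, let $\Rp_c(N)$ be the space of psc metrics that agree with it outside a compact set. The index difference is defined on $\Rp_c(N)$ as before. We only need this for products of closed manifolds with Euclidean spaces.

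\begin{itemize}
\item[(I1)] (Relative index theorem; see \cite{Bun95} and \cite[\S3]{BERW17}.) If a family equals the base point outside a compact set, its index difference depends only on a neighbourhood of that set. It is additive over disjoint sets.

\item[(I2)] (Spectral flow theorem; see \cite{Ebe17} and \cite[\S3]{BERW17}.) The suspension $\Omega\Rp_c(N)\to\Rp_c(N\times\R)$ of slowly parametrised loops preserves the index difference of families. We absorb the sign, which depends only on $\dim N$, into our conventions. For $N$ with a Euclidean factor, (I1) reduces this to the closed case, by replacing that factor with a large torus.
\end{itemize}

\section{The Spectrum $\MT$}\label{s:MT}

We prove Theorem \ref{C} one prime at a time. At irregular primes this needs a fact about Bernoulli numbers, which we establish first.

\subsection{Products of Bernoulli numbers}

Write $B_n$ for the Bernoulli numbers, $B_n(Y)$ for the Bernoulli polynomials, and
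\[
 \frac{x/2}{\sinh(x/2)}=\sum_n b_nx^n,\qquad b_n=(2^{1-n}-1)\frac{B_n}{n!}.
\]

\begin{proposition}\label{bern}
Let $p$ be a prime and let $n$ be even with $2\leq n\leq p-3$. Then $b_ib_{n-i}$ is a $p$-adic unit for some even $i$ with $0\leq i\leq n$.
\end{proposition}

The proof uses a special case of a theorem of Washington \cite{Was78}. We include an argument, which follows Sinnott's method \cite{Sin87}.

\begin{lemma}\label{wash}
Let $p$ be an odd prime and let $k\leq p-2$ be odd and positive. If $N$ is a sufficiently large power of two, then every primitive odd character $\chi\colon(\Z/N)^\times\to\overline{\mathbb F}{}_p^\times$ satisfies
\[
 \sum_{0<y<N,\ y\text{ odd}}\chi(y)B_k(y/N)\neq0 .
\]
\end{lemma}

\begin{proof}
The function $\mu(y)=B_k(\{y/N\})\in\mathbb F_p$ is odd on $(\Z/N)^\times$. Let $2^c$ be the exact power of two dividing $p^2-1$, and take $N\geq4^cp$.

Suppose that the sum vanishes. Applying powers of the Frobenius, we see that it also vanishes for $\chi^j$ whenever $j\equiv1\bmod2^c$. The kernel of $\chi^{2^c}$ consists of the classes $\pm(1+tN/2^c)$. Moreover, $\chi(1+tN/2^c)=\omega^t$ for a primitive $2^c$-th root of unity $\omega$. Orthogonality of characters gives
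\[
 \sum_{t=0}^{2^c-1}\omega^t\mu\bigl(y(1+tN/2^c)\bigr)=0\qquad\text{for all odd }y .
\]
For $y\equiv1\bmod2^c$ with $0<y<N/2^c$, this says that $y/N$ is a root of $\sum_t\omega^tB_k(Y+t/2^c)$. This polynomial has degree $k-1$ and leading coefficient $k/(\omega-1)$. But $y/N$ takes all $p$ values in $\mathbb F_p$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bern}]
Suppose that $p$ divides all the products. We apply the familiar decomposition of a cone into unimodular cones. For a primitive vector $v=(v_1,v_2)$ with non-negative entries and $v_1+v_2$ odd, put
\[
 S_v=\sum_{x,y>0\text{ odd},\ v_2x>v_1y}e^{(x\xi+y\eta)/2}.
\]
This is a rational function of $e^{\xi/2}$ and $e^{\eta/2}$. Let $S_v'\in\Q(\xi,\eta)$ be its homogeneous component of degree $n-2$ at the origin. Let $\mathcal O$ be the localisation of $\Z[\xi,\eta]$ at the prime ideal $(p)$. We claim that $S_v'\in p\mathcal O$.

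We have $S_{(1,0)}=0$. Any other $v$ has a predecessor $w$ of the same kind with $\det(v,w)=\pm1$. For $v=(0,1)$ take $w=(1,0)$. Otherwise take the unique Farey parent of $v$ with odd coordinate sum. The vector $iv+jw$ has two odd coordinates exactly when $i$ and $j$ are odd. If $\ell$ and $\ell'$ are the linear forms in $\xi,\eta$ given by $v$ and $w$, it follows that
\[
 S_v-S_w=\pm\frac1{4\sinh(\ell/2)\sinh(\ell'/2)},\qquad
 S_v'-S_w'=\pm\sum_ib_ib_{n-i}\ell^{i-1}\ell'^{\,n-i-1}.
\]
Since $\ell$ and $\ell'$ are units in $\mathcal O$, the claim follows by induction.

Now let $N\geq4$ be a power of two and let $v=(a,N/2)$ with $a>0$ odd. Put $\lambda=a\xi+N\eta/2$ and $u_y=\{(N/2-a)y/N\}$. Summing geometric series gives
\[
 S_v=\sum_{0<y<N,\ y\text{ odd}}\frac{e^{u_y\xi}}{e^\xi-1}\cdot\frac{e^{(y/N)\lambda}}{e^\lambda-1}.
\]
Thus $\xi\lambda S_v'$ is a polynomial in $\xi$ and $\lambda$, and by the claim its coefficients are divisible by $p$. The residue $c=N/2-a$ runs through $(\Z/N)^\times$. The coefficient of $\xi\lambda^{n-1}$ therefore gives
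\[
 \sum_yB_1(\{cy/N\})B_{n-1}(y/N)\equiv0\bmod p\qquad\text{for all odd }c .
\]
Multiply by $\chi(c)^{-1}$, for a primitive odd character $\chi$, and sum over $c$. The result is
\[
 \Bigl(\sum_c\chi(c)^{-1}B_1(c/N)\Bigr)\Bigl(\sum_y\chi(y)B_{n-1}(y/N)\Bigr)=0 .
\]
For large $N$ this contradicts Lemma \ref{wash}.
\end{proof}

\subsection{Maps out of projective spaces}

Let $P$ be $\CP^\infty$ or $\HP^\infty$. Let $\lambda$ be the tautological bundle, of real rank $e$ and with Euler class $u$. Then $H^*(P^{-\lambda};\Q)=u^{-1}\Q[u]$. For $\CP^\infty$, the next lemma goes back to Madsen and Schlichtkrull \cite{MS00}.

\begin{lemma}\label{lift}
Let $\psi\colon P\to P$ satisfy $\psi^*u=qu$ with $q$ prime to $p$. There is a $p$-local stable map $f\colon P_+\to P^{-\lambda}$ with $f^*u^{m-1}=(1-q^m)u^{m-1}$ for all $m\geq0$.
\end{lemma}

\begin{proof}
The sphere bundle $S(\lambda)$ is contractible, so there is a cofibre sequence
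\[
 P^{-\lambda}\longrightarrow P_+\xrightarrow{\ \tau\ }C\simeq S^{1-e}.
\]
Let $\tau'\colon P_+\to C'$ be the corresponding map for $\lambda'=\psi^*\lambda$. The bundle map covering $\psi$ induces a $p$-local equivalence $\psi_*\colon C'\to C$ with $\psi_*\tau'=\tau\psi$. It preserves the Thom class.

Contractibility of $S(\lambda)$ also provides a map $F\colon S(\lambda)\to S(\lambda')$ over the identity of $P$. By the long exact homotopy sequences, $F$ has degree $q$ on the fibres. Its fibrewise dual induces $F_*\colon C'\to C$ with $F_*\tau'=\tau$, and this map multiplies the Thom class by $q$. As $C'$ is a $p$-local sphere, $F_*=q\psi_*$. Hence $\tau\circ(1-q\psi)=0$, and we take $f$ to be a lift of $1-q\psi$.
\end{proof}

On $\CP^\infty$, a map $\psi$ exists for every integer $q$. On $\HP^\infty$, there is a map $\psi_a$ with $q=a^2$ for every odd $a$ \cite{Sul70}.

\begin{proof}[Proof of Theorem \ref{C}]
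Let $H$ be the tautological bundle on $\HP^\infty$. By the theorem of Segal and Becker \cite{Seg73,Bec74}, every class in $\widetilde{KSp}(X)$ is the pull-back of $H-1$ along a stable map $X\to\HP^\infty$. It therefore suffices to lift $H-1$ on $\HP^N$, after localising at a prime $p$. We may assume that $N\geq p$.

Let $\pm x$ be the Chern roots of $H$. For $y\in\widetilde{KSp}(\HP^N)_{(p)}$ write
\[
 \ch y=\sum_{k=1}^Ny_k\,\frac{2x^{2k}}{(2k)!}.
\]
By Segal--Becker, $y$ is the pull-back of $H-1$ along a $p$-local stable self-map of $\HP^N$. This map has degree $y_k$ on $H^{4k}$. If all $y_k$ are units, it is an equivalence. So it is enough to find such a $y$ in the image of $\alpha$.

The class $\ch y$ is a $\Z_{(p)}$-combination of functions $2\cosh(jx)$ with $j\in\Z$. Hence $y_k\bmod p$ depends only on $2k\bmod(p-1)$. Take $a=3$ if $p=2$, and let $a$ be an odd primitive root modulo $p^2$ otherwise. The map $\psi_a$ multiplies $y_k$ by $a^{2k}$. For odd $p$, the stable map $1-(\psi_a-a^{2k})^{p-1}$ thus isolates the residue class of $2k$, modulo $p$. For odd $p$ it is therefore enough to make $y_k$ a unit for one $k$ at a time, with $2\leq2k\leq p-1$. Put $n=2k+2$.

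\emph{First construction.} Compose the map of Lemma \ref{lift} for $\psi_a$ with the canonical map $(\HP^\infty)^{-H}\to\MT$, and take the reduced part. Up to sign, the Chern character of $\alpha$ on $(\HP^\infty)^{-H}$ is
\[
 \frac1{4\sinh^2(x/2)}=-\sum_{n\text{ even}}(n-1)B_n\frac{x^{n-2}}{n!}.
\]
We obtain a class in the image of $\alpha$ with
\begin{equation}\label{first}
 y_k=\pm(1-a^n)\frac{B_n}{2n}.
\end{equation}
For $p=2$, all these numbers are units, because $\nu_2(3^n-1)=\nu_2(n)+2$ and $\nu_2(B_n)=-1$. This settles the prime two.

For odd $p$, the number \eqref{first} is a unit if $p-1$ divides $n$, by von Staudt's theorem. It is a unit if $n=p+1$ and $p\geq5$, by Kummer's congruence $B_{p+1}/(p+1)\equiv1/12$. It is also a unit if $n\leq p-3$ and $p\nmid B_n$. The remaining case is $4\leq n\leq p-3$ with $p\mid B_n$.

\emph{Second construction.} At an odd prime we have $\MT\simeq\mathrm{MTSO}(4)$, which receives a map from $(\CP^\infty)^{-\lambda}\wedge(\CP^\infty)^{-\lambda}$. Precompose it with $f\wedge f$, where $f$ is the map of Lemma \ref{lift} for $q=a$. Then precompose with the map $\CP^\infty\to\CP^\infty\times\CP^\infty$ of degrees $(1,t)$, and finally with the Becker--Gottlieb transfer of $\CP^{2N+1}\to\HP^N$. The transfer sends $x^{2k}$ to $2x^{2k}$, so the resulting class has
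\[
 y_k=\pm(2k)!\sum_{i+j=n,\ i,j\geq2}(1-a^i)(1-a^j)\,b_ib_j\,t^{j-1}.
\]
Since $p\mid b_n$, Proposition \ref{bern} shows that this polynomial in $t$ is non-zero modulo $p$. Its degree is less than $p$, so $y_k$ is a unit for some integer $t$.
\end{proof}

\section{Families in Dimension Five}\label{s:five}

The goal of this section is the following theorem.

\begin{theorem}\label{rho}
There is a pointed map $\rho\colon\Omega^{\infty+2}\MT\to A$ such that $\ind\circ\rho$ and $\alpha$ agree up to sign on each homotopy group of positive degree.
\end{theorem}

As in \cite{BERW17}, we extend a fibration over a plus construction and take its fibre transport. The argument given there needs surgery invariance of the space of psc metrics on the fibre, which is not available in dimension four. We replace that space by the classifying space of a category of concordances, a device from \cite{ERW22}. Its morphism spaces involve five-manifolds, where surgery invariance holds.

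\subsection{Stable metrics}

Following \cite{ERW19}, we call a psc metric on a cobordism \emph{right-stable} if gluing it to any subsequent cobordism $Z$, with any outgoing boundary condition, is a weak equivalence. This property is invariant under isotopy and composition. If $v$ and $v\cup m$ are right-stable, then so is $m$. The metric $\tor$ on $D^5$ is right-stable by (S).

The existence theorem of \cite{ERW19} is stated for dimensions at least six. We need the following case in dimension five, and we adapt their idea of rounding corners.

\begin{lemma}\label{trace}
Let $h$ be a psc metric on a closed four-manifold $P$ that equals $d\theta^2+\tor$ near an embedded $S^1\times D^3$. Let $(P',h')$ arise by replacing this piece with the products $(S^1\times S^2\times[0,1])\cup(D^2\times S^2)$, where $D^2$ carries a torpedo metric. Then the trace $T$ of this surgery has a right-stable metric from $h$ to $h'$.
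\end{lemma}

\begin{proof}
Let $Z$ be a cobordism starting at $P'$, and let $(N,n)$ be $S^1\times S^2$ with its product psc metric. We have $T\cup Z=(D^2\times D^3)\cup Z^\angle$, where $Z^\angle$ is $Z$ with a corner along $N$. By (S) for the disc $D^2$, the space $\Rp(T\cup Z)$ with incoming condition $h$ is equivalent to the space of psc metrics on $Z^\angle$ with the induced product conditions.

Attach infinite cylinders to the two incoming faces of $Z^\angle$, and attach $N\times[0,\infty)^2$ at the corner. Round the corner inside this quadrant by a convex curve of length one that is straight near its ends, with curvature $\kappa(s)\geq0$. In normal coordinates, the end becomes $P'\times[0,\infty)$. Its metric is $h'+dr^2$, except that on the neck $N\times[0,1]$ it is
\[
 n+F(r,s)^2ds^2+dr^2,\qquad F=1+r\kappa(s).
\]
For a general function $F>0$, this metric has scalar curvature $\scal(n)-2F_{rr}/F$. Positivity is thus a convex condition on $F$.

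Let $E(F)$ be the space of psc metrics on $Z\cup(P'\times[0,\infty))$ that have this form near infinity. By (C), we have $E(1)\simeq\Rp(Z)$ and $E(1+r\kappa)\simeq\Rp(T\cup Z)$.

Choose a cut-off function $\chi$ that vanishes on $[0,\frac12]$ and equals one on $[1,\infty)$. If $F_0,F_1$ are the functions $1$ and $1+r\kappa$, in either order, then $F_0+\chi(r/L)(F_1-F_0)$ is at least one and has second $r$-derivative $O(1/L)$. For large $L$, this interpolation carries any given compact family in $E(F_0)$ into $E(F_1)$. By convexity, the result is independent of $L$ up to homotopy, and the two directions are mutually inverse.

On $\Rp(Z)\subset E(1)$, this equivalence glues on one fixed metric. Truncate that metric along a large corner and cap it off with $D^2\times D^3$. We obtain a right-stable metric on $T$ that ends in $h'$. It starts at $h$ with a lengthened neck, which is isotopic to $h$.
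\end{proof}

Let $W_g=\#^g(S^2\times S^2)$ and let $W_g^\circ$ be the complement of an open disc. Then $W_{g+1}^\circ=W_g^\circ\cup K$, where $K=(S^3\times[0,1])\#(S^2\times S^2)$. Isotope the round cylinder $S^3\times[0,1]$, relative to its boundary, until it is standard near a small circle. The surgery of Lemma \ref{trace} then gives a psc metric $h_K$ on $K$. By induction, the metric
\[
 h_g=\tor\cup h_K\cup\dots\cup h_K\cup\tor
\]
on $W_g$ bounds a right-stable metric $v_g$ on $V_g=\natural^g(S^2\times D^3)$.

\begin{lemma}\label{smale}
Let $V$ and $V'$ be compact simply connected spin five-manifolds with the same oriented boundary, which is simply connected or empty. Then they are related by interior surgeries on two-spheres.
\end{lemma}

\begin{proof}
Since $\Omega_5^{\mathrm{Spin}}=0$, there is a spin cobordism $U$ from $V$ to $V'$ relative to the boundary. By surgery we make $U$ two-connected. By duality, $H_*(U,V)$ is then free and concentrated in degree three. Smale's handle cancellation \cite{Sma62} gives a decomposition of $U$ with three-handles only.
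\end{proof}

\subsection{The concordance category}

Let $\cC_g$ be the following topological category. Its objects are the psc metrics on $W_g$ that equal $\tor$ on the distinguished disc $D^4$. A morphism $h\to h'$ is a length $l\geq0$ together with a psc metric on $W_g\times\R$. This metric is required to be $h+dt^2$ for $t\leq0$, to be $h'+dt^2$ for $t\geq l$, and to be $\tor+dt^2$ on $D^4\times\R$. Composition is concatenation. By (C), and by (S) for an arc,
\[
 \cC_g(h,h')\simeq\Rp(W_g\times[0,1])_{h,h'}.
\]
We call a morphism invertible if it is so in $\pi_0\cC_g$. The group $G_g=\mathrm{Diff}_\partial(W_g^\circ)$ acts on $\cC_g$. Inserting $h_K$ defines equivariant functors $\cC_g\to\cC_{g+1}$ that send $h_g$ to $h_{g+1}$.

\begin{proposition}\label{cat}
\begin{enumerate}
\item The map $c\colon A\to\cC_g(h_g,h_g)$, $a\mapsto a\#1$, is a weak equivalence.
\item For every $\varphi\in G_g$, there is an invertible morphism $h_g\to\varphi_*h_g$.
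\end{enumerate}
\end{proposition}

\begin{proof}
Gluing $v_g$ to both ends gives an equivalence $\cC_g(h_g,h_g)\simeq\Rp(V_g\cup\overline V_g)$. The latter space is equivalent to $\Rp(S^5)$ by Lemma \ref{smale}. Both equivalences commute with $\#$. Hence there is a morphism $x$ such that $a\mapsto a\#x$ is a weak equivalence $A\to\cC_g(h_g,h_g)$. Moving the disc shows that
\[
 a\#x\simeq c(a)\circ x\simeq x\circ c(a).
\]
The identity is homotopic to $a\#x$ for some $a$, so $x$ is invertible. Therefore $c$ is a weak equivalence.

For the second claim, $\varphi_*h_g$ bounds a right-stable metric on the copy of $V_g$ whose boundary is reparametrised by $\varphi$. By Lemma \ref{smale} and surgery invariance, it also bounds a right-stable metric $v'$ on $V_g$ itself. As $v_g$ is right-stable, $v'$ is isotopic to $v_g\cup m$ for some morphism $m\colon h_g\to\varphi_*h_g$. Then $m$ is right-stable. So precomposition with $m$ is bijective on morphism sets of $\pi_0\cC_g$, and $m$ is invertible by Yoneda's lemma.
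\end{proof}

Let $\cG_g\subset\cC_g$ consist of the objects isomorphic to $h_g$ and the invertible morphisms between them. By Proposition \ref{cat}(2), it is $G_g$-invariant. Let $B\cG_g$ be the fat realisation of its nerve.

The source-target map of $\cG_g$ has the homotopy lifting property for compact families, up to a vertical homotopy of the initial lift. Indeed, smooth the given paths of objects relative to their end points, and attach their slow suspensions. At time zero this only attaches cylinders. Consequently the projection from the nerve of $h_g/\cG_g$ to the nerve of $\cG_g$ is homotopy cartesian. The former has contractible realisation, so \cite[Proposition 1.6]{Seg74} gives $\Omega B\cG_g\simeq\cG_g(h_g,h_g)$.

Put $T_g=EG_g\times_{G_g}B\cG_g$. Passing to homotopy colimits, we obtain a homotopy fibre sequence
\[
 F\longrightarrow T\longrightarrow B=\operatorname{hocolim}_gBG_g .
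\]
The maps $c$ commute with stabilisation, so $\Omega F$ is equivalent to a union of components of $A$.

The space of spin structures on $W_g^\circ$ relative to the boundary is contractible. The theorem of Galatius and Randal-Williams \cite[Theorem 1.5]{GRW17}, which includes dimension four, therefore says that the Pontryagin--Thom map
\[
 B\longrightarrow B^+:=\Omega_0^\infty\MT
\]
is acyclic.

\begin{lemma}\label{plus}
The fibration $T\to B$ is pulled back from a fibration $T^+\to B^+$. In particular, $T\to T^+$ is acyclic.
\end{lemma}

\begin{proof}
An element of $\pi_1T_g$ is represented by $\varphi\in G_g$ and an invertible morphism $m\colon h_g\to\varphi_*h_g$. It acts on $\Omega B\cG_g$ by $x\mapsto m^{-1}\circ\varphi_*x\circ m$. This sends $a\#1$ to $a\#(m^{-1}\circ m)\simeq a\#1$. By Proposition \ref{cat}(1), the action is homotopic to the identity. Thus $\pi_1T$ acts trivially on $\pi_*F$, and the Moore--Postnikov tower of $T\to B$ consists of principal fibrations.

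Suppose that one stage is pulled back from a fibration over $B^+$. The map between the two total spaces is then acyclic. Hence the next $k$-invariant extends, and so does the next stage. Let $T^+$ be the homotopy limit of the extended tower.
\end{proof}

We define $\rho$ to be the looped fibre transport $\Omega^2B^+\to\Omega F\to A$.

\subsection{The index of the fibre transport}

\begin{proof}[Proof of Theorem \ref{rho}]
We first assign a psc metric on $W_g\times\R$ to each point of $B\cG_g$. Such a point consists of composable morphisms $m_1,\dots,m_q$, of lengths $l_i$, and of numbers $0\leq s_1\leq\dots\leq s_q\leq1$. Fix an increasing homeomorphism $\upsilon\colon[0,1]\to[-\infty,\infty]$. Place $m_i$ on the interval of length $l_i$ that starts at
\[
 \upsilon(s_i)+\sum_{j<i}l_j-\sum_j(1-s_j)l_j ,
\]
and fill the gaps with cylinders. This assignment respects the face maps. It is $G_g$-equivariant and continuous in the $C^\infty_{\mathrm{loc}}$ topology.

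Now consider a map $(Z,\partial Z)\to(BG_g,T_g)$ from a compact framed $n$-manifold. It classifies a spin $W_g$-bundle $E\to Z$. Over $\partial Z$, we have fibrewise psc metrics on $E\times\R$. After a homotopy, only compact families of objects and morphisms occur. These metrics are then uniformly psc and have bounded geometry. Extend them over $Z$ by convex interpolation with product metrics.

Let $D$ be the fibrewise Dirac operator of $E\times\R$. Adjoin a Clifford generator $\varepsilon$ with $\varepsilon^2=1$ that anticommutes with $D$. For $\delta>0$,
\begin{equation}\label{callias}
 (D+\delta t\varepsilon)^2\geq\tfrac14\scal+\delta^2t^2-\delta|dt| .
\end{equation}
Hence $D+\delta t\varepsilon$ is a Fredholm family, in the sense of \cite{Ebe16}. For small $\delta$ it is invertible over $\partial Z$. Its index lies in $KO^{-4}(Z,\partial Z)$. Evaluation on the fundamental class defines a homomorphism
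\[
 J_g\colon\Omega_n^{\mathrm{fr}}(BG_g,T_g)\longrightarrow KO_{n+4}.
\]
We compute it on two kinds of classes.

If $Z$ is closed, we may use product metrics. The operator is then the product of the Dirac family of $E$ with a harmonic oscillator of index one. By the family index theorem, $J_g[Z]$ is the $\alpha$-invariant of the closed spin manifold $E$.

Next let $\gamma\colon S^{n-2}\to A$ be pointed. Consider the disc over the base point of $BG_g$ whose boundary $S^{n-1}\to B\cG_g$ is adjoint to $c\circ\gamma$. Extend $c\circ\gamma$ convexly to metrics $m_x$ for $x\in D^{n-1}$. The family on the disc consists of the translates of the $m_x$ by $\upsilon\in[-\infty,\infty]$. Undoing the translation gives the operators $D_{m_x}+\delta(t+\upsilon)\varepsilon$. Deform them through
\[
 D_{m_x}+\delta(rt+\upsilon)\varepsilon,\qquad0\leq r\leq1 .
\]
As in \eqref{callias}, their squares are uniformly positive outside a compact set. They are uniformly positive everywhere if $x\in S^{n-2}$ or if $|\upsilon|$ is large. At $r=0$ we obtain the product of $\ind(c\circ\gamma)$ with the Bott class of $\R$. By (I1), the value of $J_g$ on the disc is $\pm\ind(\gamma)$.

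Finally, let $z\in\pi_nB^+$ with $n\geq3$. By acyclicity, its class in framed bordism is represented by a closed manifold $Z\to BG_g$. The total space over $Z$ has $\alpha$-invariant $\alpha(z)$. In $\Omega_n^{\mathrm{fr}}(B^+,T^+)$, the class of $z$ agrees up to sign with that of the disc belonging to $\gamma=\rho(z)$. By Lemma \ref{plus},
\[
 \Omega_n^{\mathrm{fr}}(B^+,T^+)\cong\operatorname{colim}_g\Omega_n^{\mathrm{fr}}(BG_g,T_g).
\]
So the two classes already agree for some finite $g$. Applying $J_g$ gives $\alpha(z)=\pm\ind(\rho(z))$.
\end{proof}

\begin{cor}\label{disc}
For every finite pointed complex $X$, each class in $\widetilde{KO}{}^{-6}(X)$ is the index difference of a pointed map $X\to A$.
\end{cor}

\begin{proof}
The space $Y=\Omega^{\infty+6}KO\simeq Sp/U$ is connected and has finite skeleta $Y_n$. By Theorem \ref{C} for $\Sigma^2Y_n$, the inclusion $Y_n\to Y$ lifts to $s\colon Y_n\to\Omega^{\infty+2}\MT$. By Theorem \ref{rho}, the map $\ind\circ\rho\circ s\colon Y_n\to Y$ is $n$-connected. Every map $X\to Y$ therefore factors through it once $n\geq\dim X$.
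\end{proof}

\begin{proof}[Proof of Theorem \ref{A} for $d\geq5$]
Put $j=d-5$. Let $X$ be a finite pointed complex and let $\xi\in\widetilde{KO}{}^{-d-1}(X)=\widetilde{KO}{}^{-6}(S^j\wedge X)$. Realise $\xi$ by a pointed map $S^j\wedge X\to A$. Suspending slowly $j$ times gives an $X$-family of psc metrics on $\R^j\times D^5$. It is standard near the boundary and outside a large cube, so it descends to $T^j\times D^5$ for a large flat torus $T^j$.

Embed $T^j\times D^5$ in a chart of $M$. By (S), we can isotope $g_0$ until it is the product of the flat metric and $\tor$ there. Insert the family. By (I1) and (I2), the resulting pointed family on $M$ has index difference $\xi$.

The unpointed statement follows by using $X_+$. For the splitting, take $X$ to be a high skeleton of the identity component of $\Omega^{\infty+d+1}KO$.
\end{proof}

\section{Obstructions in Dimension Four}\label{s:four}

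In dimension four, positivity of the scalar curvature controls the Seiberg--Witten equations as well as the Dirac operator. We use this to constrain the index difference. The method is a relative version of the arguments of Furuta \cite{Fur01} and Baraglia \cite{Bar21} for closed four-manifolds and their bundles.

Define numbers $c_s$ by $\log\cosh x=\sum_{s\geq1}c_sx^{2s}/(2s)!$. For a quaternionic bundle, $\ch$ denotes the Chern character of the underlying complex bundle, with component $\ch_{2s}$ in degree $4s$.

\begin{proposition}\label{SW}
Let $M$ be a closed connected spin four-manifold. Let $\xi\in\widetilde{KO}{}^{-5}(X)=\widetilde{KSp}(\Sigma X)$ be the index difference of a pointed family of psc metrics on $M$ over a finite complex $X$.
\begin{enumerate}
\item If $b^+(M)=0$, then $\xi=0$.
\item In general, $2^{b^+(M)}\sum_sc_s\ch_{2s}(\xi)$ lies in $\ch K(\Sigma X)$.
\end{enumerate}
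\end{proposition}

\begin{proof}
Extend the family to a family of Riemannian metrics over the cone $CX$. For each metric, consider the monopole map of the spin structure,
\[
 \mu=l+c,\qquad l(a,\phi)=(d^+a,D\phi),\qquad c(a,\phi)=(-q(\phi),a\cdot\phi).
\]
Here $a$ is a coexact one-form, $\phi$ is a positive spinor, and we use the Sobolev completions of \cite{BF04}. The map is equivariant for $G=\mathrm{Pin}(2)\subset Sp(1)$. The map $c$ is quadratic and compact, and preimages of bounded sets under $\mu$ are bounded, uniformly over compact families of metrics \cite[\S3]{BF04}.

Over $X$, the Weitzenb\"ock formula shows that $l$ is injective and that $\mu^{-1}(0)=\{0\}$. We claim that for each $R$ there is a constant $C$ such that, over $X$,
\[
 \|w\|\leq C\|\mu(w)\|\qquad\text{whenever }\|\mu(w)\|\leq R .
\]
Otherwise there is a bounded sequence $w_i\neq0$ with $\|\mu(w_i)\|/\|w_i\|\to0$. A subsequence converges to a zero of $\mu$, hence to $0$. This is impossible, because $l$ is bounded below and $c$ is quadratic. Since $l+tc=t^{-1}\mu(t\,\cdot)$, the maps $l+tc$ over $X$ have uniformly bounded preimages of bounded sets for $0\leq t\leq1$.

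We now form a family over $CX\cup(X\times[0,1])\cup CX\simeq\Sigma X$. On the first cone we use $\mu$, and on the cylinder we use $l+tc$. On the second cone we use $d^+$ for the mirrored metrics, together with the identity on negative spinors. The spinor spaces are clutched by the invertible operators $D$. The spinorial part of the linearisation of this family has index $\xi$.

Finite-dimensional approximation \cite[\S2]{BF04} gives a fibrewise pointed $G$-map
\[
 f\colon S^{V_0\oplus V_1}\longrightarrow S^{W_0\oplus W_1}\qquad\text{over }\Sigma X .
\]
Here $V_1,W_1$ are quaternionic bundles with $[V_1]-[W_1]=\xi$. On the real bundles $V_0,W_0$, the circle acts trivially and $j\in G$ acts by $-1$. On $S^{V_0}$, the map $f$ is a linear inclusion $V_0\subset W_0$ with cokernel $H^+(M)$.

(1) Here $V_0=W_0$. Thus $f$ is a stable map $S^{V_1}\to S^{W_1}$ that preserves the zero sections. The equivariant $KO$-theory Euler classes therefore satisfy $e(W_1)=\delta\,e(V_1)$ for some $\delta\in KO_G^0(\Sigma X)$.

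Both Euler classes are restricted from $Sp(1)$. The transfer from $G$ to $Sp(1)$ is $KO_{Sp(1)}^*(\Sigma X)$-linear. It sends $1$ to $1$, because $Sp(1)/G=\mathbb{RP}^2$ is rationally acyclic. Hence $e(V_1)$ divides $e(W_1)$ in the polynomial ring
\[
 KO_{Sp(1)}^*(\Sigma X)=KO^*(\Sigma X)[H],
\]
where $H$ is the standard representation, placed in degree four. A quaternionic line bundle $L$ has Euler class $H-L$. By the splitting principle, a bundle $V$ of rank $r$ has Euler class $H^r-[V]H^{r-1}+\cdots$. Two monic polynomials of the same degree are equal if one divides the other. So $[V_1]=[W_1]$.

(2) Apply the equivariant complex Thom isomorphism to $f\wedge f$ and restrict to the zero sections. With $V=V_0\oplus V_1$ and $W=W_0\oplus W_1$, we obtain
\[
 \lambda_{-1}(W\otimes\mathbb C)=\delta\,\lambda_{-1}(V\otimes\mathbb C),\qquad\delta\in K(\Sigma X)\otimes R(G).
\]
Evaluate the characters of $G$ at $j$, where they take integer values, and apply $\ch$. The contributions of $V_0$ and $W_0$ are invertible and have quotient $2^{b^+}$. A quaternionic bundle with Chern roots $\pm x_i$ contributes $\prod_i4\cosh^2x_i$. Products of reduced classes vanish on a suspension, so
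\[
 \ch\delta(j)=2^{b^+}\Bigl(1-\sum_sc_s\ch_{2s}(\xi)\Bigr).\qedhere
\]
\end{proof}

Let $\xi_N\in\widetilde{KSp}(S^4\wedge\CP^N)$ be the product of the generator of $\widetilde{KSp}(S^4)$ with the reduced real tautological bundle. If $\sigma$ generates $H^4(S^4;\Z)$, then $\ch\xi_N=\sigma(2\cosh x-2)$.

\begin{lemma}\label{tanh}
Let $M$ be a closed connected spin four-manifold and let $q\geq1$. For large $N$, no pointed family of psc metrics on $M$ over $\Sigma^3\CP^N$ has an index difference with Chern character $q\ch\xi_N$.
\end{lemma}

\begin{proof}
We have
\[
 \sum_sc_s\ch_{2s}(\xi_N)=2\sigma\bigl((\log\cosh)''(x)-1\bigr)=-2\sigma\tanh^2x .
\]
Put $z=e^x-1$. If such a family exists, Proposition \ref{SW}(2) says that the Taylor coefficients of
\[
 2^{b^++1}q\Bigl(\frac{z^2+2z}{z^2+2z+2}\Bigr)^2
\]
are integers up to degree $N$. This function has poles at $-1\pm i$, so its radius of convergence is $\sqrt2$. Its coefficients therefore tend to zero, and infinitely many are non-zero. They cannot all be integers.
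\end{proof}

\begin{proof}[Proof of Theorem \ref{A} for $d\leq4$]
There are no psc metrics for $d\leq1$. For $d=2,3$, the space $\Rp(M)$ is contractible. For $d=4$, Lemma \ref{tanh} shows that $\xi_N$ is not realised for large $N$, whichever metric the family takes at the base point.
\end{proof}

To prove Theorem \ref{B}, we recall two facts from \cite{Her23}. An element of $\pi_n\Conc(M)$ is a concordance class of metrics in $\Rp_c(M\times\R^n)$. For spin $M$, the index difference of such a metric depends only on its class.

Suspension also defines a map
\[
 \susp'\colon\Rp_c(M\times\R)\longrightarrow\Omega\Conc(M).
\]
Indeed, a slow block map $\R^n\to\Rp_c(M\times\R)$ suspends to an $(n+1)$-cube of $\Conc(M)$ whose first two faces are the base point. The proof in \cite{Her23} that slow block maps model the space of metrics only uses reparametrisations, so it preserves the support condition. By (I2), both $\susp$ and $\susp'$ preserve the index difference on homotopy groups.

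\begin{proof}[Proof of Theorem \ref{B}]
By (S) and Corollary \ref{disc}, every class in $\widetilde{KO}{}^{-6}(X)$ is realised by a pointed family in $\Rp_c(M\times\R)$ that varies only inside a disc. If $M$ is not spin, we mean here the index difference of the underlying map $X\to A$.

(1) The vanishing is Proposition \ref{SW}(1). Taking $X=S^{k-1}$ and applying $\susp'$ shows that $\pi_k\Conc(M)\to KO_{k+5}$ is surjective for $k\geq1$. The target is non-zero for $k\equiv3,4,5,7\bmod8$, while the composite with $\pi_k(\susp)$ is zero.

(2) Let $\hat M\to M$ be a connected spin cover with $q$ sheets. Put $X=\Sigma^2\CP^N$ and choose $\gamma\colon X\to\Rp_c(M\times\R)$ as above for $\xi_N\in\widetilde{KO}{}^{-6}(X)$. Its lift to $\hat M\times\R$ varies in $q$ coherently oriented discs. By (I1), the lift has index difference $q\xi_N$.

Suppose that $\susp$ is a weak equivalence. Then there is a map $\gamma'\colon X\to\Omega\Rp(M)$ with $\Omega\susp\circ\gamma'\simeq\susp'\circ\gamma$. Let $\xi'$ be the index difference of the lift of $\gamma'$ to $\hat M$. On every sphere mapping to $X$, the two families suspend to concordant block metrics. Concordances lift to $\hat M$, so $\xi'$ and $q\xi_N$ agree on all such spheres.

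Since $X$ is a suspension, spherical classes span its reduced rational homology. Hence $\ch\xi'=q\ch\xi_N$. For large $N$, this contradicts Lemma \ref{tanh} for $\hat M$.
\end{proof}

\section{What Is Left Open}\label{s:open}

Theorem \ref{A} shows where the method of \cite[Theorem D]{Her23} ends. For $d\geq5$, every untwisted index class of a block family over a finite complex is also the index class of a family of metrics. So this index cannot show that $\susp$ fails to be surjective. If the index difference is injective on $\pi_k\Conc(M)$ for some $k\geq1$, then Theorem \ref{A} shows that $\pi_k(\susp)$ is split surjective.

The strong concordance-implies-isotopy conjecture remains open for $d\geq5$. Our argument in dimension four says nothing about non-orientable manifolds, or about manifolds such as $\CP^2$ that have no finite spin cover. Finally, we have split the index difference over each finite skeleton of $\Omega^{\infty+d+1}KO$, but we have not shown that these splittings can be chosen compatibly.

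\end{document}
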